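\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\by}{\mathbf y}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dist}{dist}

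\begin{document}
\title[Lifespan of pulsating Lane--Emden stars]{On the Pulsations of a Self-Gravitating Polytropic Gas with Free Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spherically symmetric motions of an inviscid polytropic gas in three dimensions, surrounded by vacuum and held together by its own gravity. The equilibria are the Lane--Emden stars, which are linearly stable when the adiabatic exponent $\gamma$ exceeds $4/3$. We prove that radial perturbations of size $\epsilon$, in suitable weighted norms, remain classical and of size $\epsilon$ for a time at least $c\epsilon^{-2}$. The only hypothesis is that no pulsation frequency is a multiple of the frequency with which sound travels from the center to the surface and back. We show that this holds for all $\gamma>4/3$ apart from a set which is finite outside each neighborhood of $5/3$. The direct energy method reaches only the time $\epsilon^{-1}$, which is also the time at which shocks form in a homogeneous gas in a tube. The proof rests on a change of space-time coordinates after which the speed of sound is constant up to quadratic terms, combined with a normal form for the remaining interactions.
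\end{abstract}
\maketitle

\section{Introduction}

We study a compressible inviscid gas which fills a bounded region $\Omega(t)\subset\R^3$, is surrounded by vacuum, and moves under its own gravitational attraction. Its density $\rho$, velocity $\mathbf v$ and pressure $P$ obey the Euler--Poisson system
\begin{equation}\label{EP}
\begin{cases}
\rho_t+\nabla\cdot(\rho\mathbf v)=0&\text{in }\Omega(t),\\
\rho(\mathbf v_t+\mathbf v\cdot\nabla\mathbf v)=-\nabla P-\rho\nabla\phi&\text{in }\Omega(t),\\
\rho=0&\text{on }\partial\Omega(t).
\end{cases}
\end{equation}
The boundary moves with the gas, and $\phi$ is the Newtonian potential, $\Delta\phi=\rho\chi_{\Omega(t)}$. The gas is polytropic, and in suitable units
\[
P=\frac{\rho^\gamma}{n+1},\qquad \gamma=1+\frac1n .
\]
Up to scaling, the static radial solution is the Lane--Emden star $\rho=w(|\mathbf x|)^n$, where
\begin{equation}\label{LE}
w''+\frac2xw'+w^n=0,\qquad w(0)=1,\quad w'(0)=0 .
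\end{equation}
For $0\le n<5$ the function $w$ decreases to a first zero $R$, the radius of the star, and $w'(R)<0$; see \cite{Ch}. The star is linearly stable when $\gamma>4/3$, that is, when $0<n<3$.

Whether small pulsations of a linearly stable star stay smooth is a basic question about \eqref{EP}. There is no dissipation, and waves cannot escape. Moreover, in a homogeneous gas in a closed tube, sound waves of amplitude $\epsilon$ form shocks in a time of order $\epsilon^{-1}$ \cite{Lax}. Our aim is to show that radial pulsations of a star behave differently: they remain smooth for a time of order $\epsilon^{-2}$.

We first write the problem as a scalar equation. Label each spherical shell by the radius $x\in[0,R]$ which encloses the same mass in the star, and let $r=x(1+y(t,x))$ be its position. The density on the shell is $w^n/J$, where
\[
J=(1+y)^2(1+y+xy_x).
\]
Put
\[
g=-\frac{w'}x=\frac1{x^3}\int_0^xs^2w^n\,ds>0,\qquad \ell=\frac1\pi\int_0^R\frac{dx}{\sqrt w},\qquad \theta(x)=\frac1\ell\int_0^x\frac{ds}{\sqrt{w(s)}}\in[0,\pi].
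\]
The momentum equation is $r_{tt}+r^2x^{-2}w^{-n}P_x+x^3g\,r^{-2}=0$. We take $\sqrt n\,\ell$ as the unit of time, so that sound needs the time $\theta(x)$ to go from the center to $x$. The equation becomes
\begin{equation}\label{eq}
y_{tt}+\cN(y)=0,\qquad \cN(y)=\ell^2\Big[\frac{(1+y)^2}{\gamma xw^n}\,\partial_x\big(w^{n+1}J^{-\gamma}\big)+\frac{ng}{(1+y)^2}\Big].
\end{equation}
We have $\cN(0)=0$, and the linearization of $\cN$ at $0$ is
\begin{equation}\label{L}
\cL f=-\Div f_\theta+qf,\qquad \Div f:=\varrho^{-1}(\varrho f)_\theta,\qquad \varrho=x^4w^{n+\frac12},\qquad q=(3-n)\ell^2g .
\end{equation}
For $n<3$ this operator has simple eigenvalues $0<\omega_0^2<\omega_1^2<\cdots$. The numbers $\omega_a>0$ are the pulsation frequencies. Our hypothesis is
\begin{equation}\label{H}
\omega_a\notin\Z\qquad\text{for all }a\ge0. \tag{H}
\end{equation}
It says that no period of pulsation divides the time $2\pi$ which sound needs for a round trip.

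The \emph{size} of the data is measured by weighted norms of $k+1$ time derivatives, and the data are \emph{admissible} if these norms are finite; see Definition \ref{def:adm}. Our main results are the following.

\begin{theorem}\label{thm:main}
Let $\gamma>4/3$ satisfy \eqref{H}, and let $k\ge20$ be an integer. There are $\epsilon_0,c,C>0$ with the following property. For all admissible data of size at most $\epsilon\le\epsilon_0$, equation \eqref{eq} has a unique classical solution for $|t|\le c\epsilon^{-2}$, and at each of these times $(y,y_t)$ is admissible and of size at most $C\epsilon$. In particular
\[
|y|+|y_t|+|y_x|+|y_{tx}|+|y_{xx}|\le C\epsilon\qquad\text{for }|t|\le c\epsilon^{-2},\ 0<x<R,
\]
so neither a shock nor a singularity at the surface or the center forms during this time.
\end{theorem}

\begin{theorem}\label{thm:gen}
For every $\delta>0$, condition \eqref{H} fails for only finitely many $\gamma>4/3$ with $|\gamma-\frac53|\ge\delta$. For each $\gamma>4/3$, including $\gamma=5/3$, we have $\omega_a\notin\Z$ for all large $a$.
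\end{theorem}

\begin{remark}
If $f_0,f_1$ are smooth, even in $x$, and vanish near $x=R$, then $(\epsilon f_0,\epsilon f_1)$ is admissible and of size $O(\epsilon)$. By Lemma \ref{lem:Y}, any finite superposition of linear modes of amplitude $\epsilon$ also becomes admissible after a correction of order $\epsilon^2$. It is no restriction that the data have the mass of the star, because for $\gamma\ne4/3$ scaling produces stars of every mass.
\end{remark}

\begin{remark}
We treat only radial motions, and we do not claim that the exponent $2$ is optimal. Condition \eqref{H} does fail for at least one $\gamma$ (see the end of Appendix \ref{app}), and we leave open what happens there. For a given exponent, such as $5/3$, it amounts to finitely many inequalities, which we have not checked.
\end{remark}

We briefly recall earlier work. The spectrum of $\cL$ is studied in \cite{Be,Lin}. Local well-posedness with a physical vacuum boundary was established for the Euler equations in \cite{CS,JM,IT}, and for \eqref{EP} in \cite{LXZ,GL}. For $6/5<\gamma<4/3$ the stars are nonlinearly unstable \cite{J14}. For $\gamma>4/3$ they are stable in norms at the level of the energy, either as long as a solution exists or within a class of weak solutions \cite{Rein,LWZ}, and global radial weak solutions are constructed in \cite{CHWY}. These results do not exclude shocks. Global strong solutions are known in the presence of viscosity \cite{LXZ2} and near expanding stars \cite{HJ}.

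The results closest to ours are those of Makino \cite{Ma} and Jang \cite{J16}, who constructed classical solutions near a linear pulsation on time intervals that become long as the amplitude decreases. To our knowledge, no earlier result on classical solutions near an inviscid Lane--Emden star goes beyond the time scale $\epsilon^{-1}$. For incompressible fluids much more is known. The lifespan $\epsilon^{-2}$ was proved for a self-gravitating disc by Bieri, Miao, Shahshahani and Wu \cite{BMSW}, and extended lifespans for water waves are obtained, for instance, in \cite{Wu,BFF,BFP,FMM}. Delort \cite{De} treated quasilinear Klein--Gordon equations on the circle. The observation that a nonresonant acoustic spectrum can prevent shocks underlies the construction of time-periodic sound waves by Temple and Young \cite{TY}.

We now describe the proof. We follow the strategy of \cite{BMSW}, which goes back to \cite{Wu}. There the quadratic terms are removed by two separate devices. A change of coordinates makes the coefficients of the principal part constant up to quadratic errors, and a change of unknown takes care of the rest. The separation is important, because a normal form as in \cite{Sh} loses derivatives when it is applied to the principal part.

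For \eqref{eq} the principal part is $\partial_t^2-(1+m)\partial_\theta^2$, where $1+m$ is the square of the speed of sound and $m$ is of order $\epsilon$. Suppose that $\Psi_0$ solves
\begin{equation}\label{coord}
(\partial_t^2-\partial_\theta^2)\Psi_0=-\tfrac12m,\qquad \partial_\theta\Psi_0=0\ \text{ at }\theta=0,\pi .
\end{equation}
Then the coordinates $t'=t-\partial_t\Psi_0$ and $\theta'=\theta-\partial_\theta\Psi_0$ keep the center and the surface fixed, and in them the speed of sound is $1+O(\epsilon^2)$. To leading order $m$ oscillates with the frequencies $\omega_a$, while the left side of \eqref{coord} has integer frequencies. So \eqref{H} is the condition for $\Psi_0$ to stay of order $\epsilon$.

After this step the remaining cubic terms in the energy identity gain a derivative. They can be removed if the sums $\pm\omega_{a_1}\pm\omega_{a_2}\pm\omega_{a_3}$ are not too small. Here a star differs from a tube. Its frequencies satisfy $\omega_a=a+\frac54+\frac n2+O(1/a)$, as is known in asteroseismology \cite{TT}. The shift, which is produced by the center and the vacuum boundary, destroys the resonances responsible for steepening. It is an integer exactly when $\gamma=5/3$, and in that case we use the next term of the expansion.

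We implement both steps as corrections to the energy, in the manner of \cite{HITW}. Finitely many exact resonances may survive, and we handle them through the Hamiltonian structure, as in \cite{BFF}. A last difficulty is that $w$ is not smooth at $x=R$ unless $n$ is an integer. For this reason we differentiate the equation only in time, as in \cite{DH}, and we arrange the argument so that it needs just two derivatives of the coefficients.

\subsection{Organization of the paper}
Section \ref{sec:tools} contains the function spaces and the elliptic estimates. The two transformations are constructed in Section \ref{sec:nf}, in terms of solutions of the linear equation. Section \ref{sec:rel} compares these with the true solution. The energy estimate is proved in Section \ref{sec:energy}, and Theorem \ref{thm:main} in Section \ref{sec:long}. Local existence is stated in Section \ref{sec:nf} and proved in Section \ref{sec:lwp}. Appendix \ref{app} contains what we need about the spectrum, including the proof of Theorem \ref{thm:gen}.

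\section{Analysis Tools}\label{sec:tools}

We regard all functions of $x$ as functions of $\theta\in[0,\pi]$. Let
\[
\cX=\{f\in W^{2,\infty}(0,\pi):\ f_\theta(0)=f_\theta(\pi)=0\}.
\]
This is a Banach algebra, and $|f_\theta|\lesssim\|f\|_\cX\sin\theta$. We say that $f\in\cX$ near an endpoint if the two conditions hold locally there. Let $s$ denote the distance to that endpoint. If $f\in\cX$ near the endpoint, then so is $\int_0^1\vartheta^{\lambda}f(\vartheta s)\,d\vartheta$ for $\lambda\ge0$. In particular
\begin{equation}\label{odd}
\|\beta/\sin\theta\|_\cX\lesssim\|\beta_\theta\|_\cX\qquad\text{if }\beta(0)=\beta(\pi)=0 .
\end{equation}

\begin{lemma}\label{lem:coef}
The functions $x/\sin\frac\theta2$, $\sqrt w/\cos\frac\theta2$, $g$ and their reciprocals are bounded in $\cX$, uniformly for $0\le n\le3$. Consequently
\begin{equation}\label{rho}
\varrho=h^2\sin^4\tfrac\theta2\,\cos^{2n+1}\tfrac\theta2,\qquad h^{\pm1}\in\cX,\qquad \sin\theta\,\varrho_\theta/\varrho\in\cX .
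\end{equation}
\end{lemma}
\begin{proof}
Near the center $w$ is an even analytic function of $x$, so $x$ is an odd analytic function of $\theta$. In the interior everything is smooth. It remains to look near $\theta=\pi$. With $S=\sqrt w$, equation \eqref{LE} gives
\begin{equation}\label{ode}
x_\theta=\ell S,\qquad S_\theta=-\tfrac\ell2xg,\qquad g_\theta=\frac\ell x\big(S^{2n+1}-3gS\big).
\end{equation}
Thus $S$ is $C^1$ and vanishes at $\pi$. Hence $x_\theta$ and $g_\theta$ are Lipschitz and vanish at $\pi$, that is, $x,g\in\cX$ near $\pi$. Then $S_\theta\in\cX$ near $\pi$ and $S_\theta(\pi)<0$, and averaging gives the claim for $S/\cos\frac\theta2$. The bounds are uniform because $w,R,\ell$ depend continuously on $n$. Finally, $\varrho=x^4S^{2n+1}$ and $\varrho_\theta/\varrho=4\ell S/x-(n+\frac12)\ell xg/S$.
\end{proof}

From now on $0<n<3$, except in the appendix. The spaces $L^p$ and the inner product $\ip\cdot\cdot$ refer to the measure $\varrho\,d\theta$. Let $\cH^1=\{f\in L^2:f_\theta\in L^2\}$. Since $\varrho$ vanishes at least linearly at the endpoints, $C_c^\infty(0,\pi)$ is dense in $\cH^1$. We realize $\cL$ as the positive self-adjoint operator with form domain $\cH^1$, and we let $\cH^s$, $s\in\R$, be the scale with norms $\|\cL^{s/2}f\|_{L^2}$. By Lemma \ref{lem:asym}, $\cL$ has an orthonormal basis of eigenfunctions $\varphi_a$, and $\omega_a\sim a$ for large $a$. For a space $Z$ we give $\cL^{-1}Z$ the norm $\|\cL f\|_Z$, and we set
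\[
\cY=\cL^{-1}\cX .
\]

\begin{lemma}\label{lem:ell}
The operator $\cL^{-1}$ is bounded from $L^2$ to $L^4$, from $L^4$ to $L^\infty$, and from $L^\infty$ to $\cX$. In particular $\cH^8\subset\cY$. The operator $\partial_\theta\cL^{-1}$ is bounded on $L^p$ for $p=2,4,\infty$. For $f\in\cY$, the functions
\[
f,\qquad \Div f_\theta,\qquad f_\theta/\sin\theta,\qquad xf_x
\]
are bounded in $\cX$ by $C\|f\|_\cY$, and $f_x,f_{xx}$ are bounded in $L^\infty$ by $C\|f\|_\cY$.
\end{lemma}
\begin{proof}
Let $f=\cL^{-1}F$ and $G=F-qf$, so that $(\varrho f_\theta)_\theta=-\varrho G$. Then $\varrho f_\theta$ has limits at both endpoints. They vanish, because $\varrho f_\theta^2$ is integrable and $1/\varrho$ is not. Near an endpoint $\varrho=s^{d-1}\tilde\varrho$ with $\tilde\varrho^{\pm1}\in\cX$, where $d=5$ or $d=2n+2$. In both cases $d<8$. Thus
\begin{equation}\label{hardy}
\frac{\partial_sf}s=-\frac1{\tilde\varrho(s)}\int_0^1\vartheta^{d-1}(\tilde\varrho G)(\vartheta s)\,d\vartheta,\qquad |\partial_sf|\lesssim s^{1-d/p}\|G\|_{L^p}.
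\end{equation}
The right side of the inequality belongs to $L^p$.

We apply \eqref{hardy} with $p=2,4,\infty$ in turn. At each step $G\in L^p$ by the previous one. For $p=2$, integration gives $|f|\lesssim s^{-\lambda}$ for every $\lambda>\max(0,\frac d2-2)$. We can take $\lambda<d/4$, so $f\in L^4$. For $p=4$ we have $1-\frac d4>-1$, so $f$ is bounded. For $p=\infty$ we get $|f_\theta|\lesssim\sin\theta$, and then $f_{\theta\theta}=-G-(\varrho_\theta/\varrho)f_\theta$ is bounded.

If $F\in\cX$, then $G\in\cX$, and the identity in \eqref{hardy} gives $f_\theta/\sin\theta\in\cX$. The assertions about $x$-derivatives follow from $\partial_x=(\ell\sqrt w)^{-1}\partial_\theta$ and Lemma \ref{lem:coef}.
\end{proof}

For $m,b\in\cX$ we write $\cK_{m,b}f=-\Div(mf_\theta)+bf$. This operator is symmetric.

\begin{lemma}\label{lem:K}
The operator $\cK_{m,b}$ maps $\cL^{-1}Z$ to $Z$ for $Z=\cH^{-1},L^2,L^4,L^\infty,\cH^1$. The operator $\cK_{m,b}-m\cL$ maps $\cH^1$ to $L^2$ and $\cH^2$ to $\cH^1$. All these norms are at most $C(\|m\|_\cX+\|b\|_\cX)$.
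\end{lemma}
\begin{proof}
The case $Z=\cH^{-1}$ is immediate. For the others we use Lemma \ref{lem:ell} and the identities
\begin{gather*}
(\cK_{m,b}-m\cL)f=-m_\theta f_\theta+(b-mq)f,\\
(m_\theta f_\theta)_\theta=\big(m_{\theta\theta}-m_\theta\varrho_\theta/\varrho\big)f_\theta+m_\theta(qf-\cL f).
\end{gather*}
The function $m_\theta\varrho_\theta/\varrho$ is bounded by \eqref{rho}.
\end{proof}

\begin{lemma}\label{lem:N}
The map $\cN$ is analytic from a neighborhood of $0$ in $\cY$ to $\cX$. Its derivative is
\begin{equation}\label{A}
\cA(y):=d\cN(y)=\cL+\cK_{m(y),b(y)},\qquad m(y)=(1+y)^4J^{-\gamma-1}-1 .
\end{equation}
Here $m$ and $b$ are analytic maps into $\cX$ which vanish at $0$.
\end{lemma}
\begin{proof}
Carrying out the differentiation in \eqref{eq}, we find
\begin{align*}
\cN(y)={}&-(1+y)^3J^{-\gamma-1}\Big[(1+y)\big(\Div y_\theta+(n+1)\ell^2g\,xy_x\big)+2y_\theta^2\Big]\\
&+n\ell^2g\big[(1+y)^{-2}-(1+y)^2J^{-\gamma}\big].
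\end{align*}
By Lemma \ref{lem:ell} this is an analytic function of elements of $\cX$ that depend linearly and boundedly on $y\in\cY$. Its linear part is \eqref{L}.

Next, $\varrho\,d\theta$ is a constant multiple of $x^4w^n\,dx$. With respect to the latter measure, $\cN$ is the Euler--Lagrange operator of
\[
n\ell^2\int\Big(\frac1\gamma x^2w^{n+1}J^{1-\gamma}-\frac{x^4w^ng}{1+y}\Big)dx .
\]
So $d\cN(y)$ is a real, formally symmetric differential operator of second order, with leading term $-(1+m(y))\partial_\theta^2$. Such an operator equals $f\mapsto-\Div((1+m)f_\theta)+(d\cN(y)1)f$. Since $1\in\cY$, we may take $b(y)=d\cN(y)1-q\in\cX$.
\end{proof}

Differentiating \eqref{A}, we see that for $i\ge2$ the map $f\mapsto d^i\cN(y)[u_1,\dots,u_{i-1},f]$ is an operator $\cK$, with coefficients bounded in $\cX$ by $C\prod\|u_l\|_\cY$. So the last argument may be taken in any of the spaces of Lemma \ref{lem:K}. We write
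\[
m_1=dm(0),\qquad b_1=db(0),\qquad \cB[u]f=d^2\cN(0)[u,f]=\cK_{m_1[u],b_1[u]}f .
\]
The form $\ip{\cB[u]f}{f'}$ on $\cY^3$ is symmetric in $(u,f)$ and in $(f,f')$. Hence it is symmetric in all three arguments.

Fix $k\ge20$. Let $\cN_j(y_0,\dots,y_j)$ be the expression for $\partial_t^j\cN(y)$ in terms of $y_l=\partial_t^ly$. For $j\ge1$ it is a linear combination of terms
\begin{equation}\label{faa}
d^i\cN(y_0)[y_{l_1},\dots,y_{l_i}],\qquad 1\le l_1\le\dots\le l_i,\qquad l_1+\dots+l_i=j .
\end{equation}
Define
\begin{gather*}
Z_k=\cH^{-1},\qquad Z_{k-1}=Z_{k-2}=L^2,\qquad Z_{k-3}=Z_{k-4}=L^4,\\
Z_{k-5}=Z_{k-6}=L^\infty,\qquad Z_j=\cX\quad(j\le k-7),\\
X_j=\cL^{-1}Z_j\quad(j\le k),\qquad X_{k+1}=L^2,\qquad X_{k+2}=\cH^{-1}.
\end{gather*}
Thus $X_k=\cH^1$, $X_{k-1}=\cH^2$, and $X_j=\cY$ for $j\le k-7$. By Lemma \ref{lem:ell}, $X_j\subset X_{j+1}$ and $X_{j+2}\subset Z_j$.

In \eqref{faa} all indices but the last are at most $j/2$, and $k/2+1\le k-7$. Lemmas \ref{lem:K} and \ref{lem:N} therefore show that for $\iota\in\{0,1\}$ and $j+\iota\le k$,
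\begin{equation}\label{Nj}
\cN_j:\ \textstyle\prod_{l\le j}X_{l+\iota}\to Z_{j+\iota}\quad\text{is analytic near $0$, with linear part }\cL y_j .
\end{equation}

\begin{definition}\label{def:adm}
A pair $(y_0,y_1)\in\cY\times\cY$, with $y_0$ in the neighborhood of Lemma \ref{lem:N}, is \emph{admissible} if the relations
\begin{equation}\label{comp}
y_{j+2}+\cN_j(y_0,\dots,y_j)=0,\qquad 0\le j\le k-1,
\end{equation}
define functions $y_j\in X_j$ for all $j\le k+1$. Its \emph{size} is $\sum_{j=0}^{k+1}\|y_j\|_{X_j}$.
\end{definition}

Finally we record the consequence of \eqref{H} that we shall use. It is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:div}
Assume \eqref{H}. There are $\delta>0$ and $K$ such that $\dist(\omega_a,\Z)\ge\delta/\omega_a$ for all $a$, and such that every sum $\Lambda=\pm\omega_{a_1}\pm\omega_{a_2}\pm\omega_{a_3}$ satisfies
\[
|\Lambda|\ge\delta/\omega_{a_1},\qquad\text{or else}\qquad \Lambda=0\ \text{ and }\ a_1,a_2,a_3\le K .
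\]
\end{lemma}

\section{The Normal Form Transformation}\label{sec:nf}

We start from the following local result, whose proof is deferred to Section \ref{sec:lwp}. It does not require \eqref{H}.

\begin{theorem}\label{thm:lwp}
There are $\epsilon_1,C>0$ such that for admissible data of size $\epsilon\le\epsilon_1$, equation \eqref{eq} has a unique solution $y\in C^2([-1,1];\cY)$. It satisfies $\partial_t^jy\in C([-1,1];X_j)$ for $j\le k+2$, and
\[
\partial_t^{j+2}y+\cN_j(y,\dots,\partial_t^jy)=0\qquad\text{for }j\le k .
\]
At each time $(y,y_t)$ is admissible and of size at most $C\epsilon$.
\end{theorem}

In the rest of this section, and in Sections \ref{sec:energy} and \ref{sec:long}, we assume \eqref{H}. Our unknown will be $V=(\partial_t^ky,\partial_t^{k+1}y)$. Accordingly, let $\cV^s=\cH^{s+1}\times\cH^s$, with norm $\|\cdot\|_s$, and for $V=(v,v')$ let $\bL V=(v',-\cL v)$. The group $e^{\tau\bL}$ is isometric on each $\cV^s$.

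Given $V$, let $\by(\tau)$ be the solution of $\by''+\cL\by=0$ with $(\by^{(k)},\by^{(k+1)})(0)=V$, and put $z_j=z_j(V)=\by^{(j)}(0)$. Then
\begin{equation}\label{z}
\begin{gathered}
z_k=v,\qquad z_{k+1}=v',\qquad z_{j+2}=-\cL z_j,\\
z_j(\bL V)=z_{j+1}(V),\qquad \|z_j\|_{\cH^{k+1-j+s}}\le\|V\|_s .
\end{gathered}
\end{equation}
Since $\cH^8\subset\cY$ and $k\ge20$, we have in particular
\begin{equation}\label{low}
\|z_j\|_\cY\lesssim\|V\|_{-3}\qquad\text{for }j\le k/2 .
\end{equation}

\subsection{The change of coordinates}
We solve \eqref{coord} one mode at a time. The solution is multiplied by $2k+1$, which accounts for the $k$ derivatives in the energy.

\begin{proposition}\label{prop:coord}
There are functions $\alpha,\beta,\mu$ of $\theta$, depending linearly on $V$, with the following properties. Write $\dot\alpha(V)=\alpha(\bL V)$, and similarly for $\beta$ and $\mu$. Then $\beta$ vanishes at the endpoints,
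\begin{equation}\label{hom}
\dot\alpha-\beta_\theta=-(k+\tfrac12)m_1[z_1],\qquad \dot\beta=\alpha_\theta,\qquad \mu=\tfrac12\Div\beta-\tfrac12\dot\alpha-k\,m_1[z_1],
\end{equation}
and
\begin{equation}\label{abm}
\|(\alpha,\dot\alpha,\mu,\dot\mu,\beta_\theta,\dot\beta_\theta,\Div\beta)\|_\cX\lesssim\|V\|_{-3}.
\end{equation}
\end{proposition}
\begin{proof}
Let $\psi_a$ solve
\[
\psi_a''+\omega_a^2\psi_a=(k+\tfrac12)m_1[\varphi_a],\qquad \psi_a'(0)=\psi_a'(\pi)=0 .
\]
The Green function of this problem is $\cos(\omega_a\theta_<)\cos(\omega_a(\pi-\theta_>))/(\omega_a\sin\pi\omega_a)$, where $\theta_<$ and $\theta_>$ are the smaller and the larger of its two arguments. By Lemma \ref{lem:div} it is bounded uniformly in $a$. Also $\|m_1[\varphi_a]\|_\cX\lesssim\omega_a^8$. Hence $\|\psi_a\|_{L^\infty}\lesssim\omega_a^8$, and the equation gives $\|\psi_a\|_\cX\lesssim\omega_a^{10}$ and $\|\psi_a''\|_\cX\lesssim\omega_a^{12}$.

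Set $\Psi[u]=\sum_a\ip u{\varphi_a}\psi_a$. Then
\[
\|\Psi[u]\|_\cX+\|\Psi[u]_{\theta\theta}\|_\cX\lesssim\|u\|_{\cH^{13}},\qquad \Psi[\cL u]+\Psi[u]_{\theta\theta}=(k+\tfrac12)m_1[u]\quad(u\in\cH^{15}).
\]
We take $\alpha=\Psi[z_2]$ and $\beta=\Psi[z_1]_\theta$, and we define $\mu$ by \eqref{hom}. The first two identities in \eqref{hom} follow from \eqref{z}. The functions in \eqref{abm} involve only $z_1,\dots,z_4$, and these lie in $\cH^{k-6}\subset\cH^{14}$ when $V\in\cV^{-3}$. Finally,
\[
\Div\beta=\beta_\theta+\frac{\beta}{\sin\theta}\cdot\frac{\sin\theta\,\varrho_\theta}{\varrho}
\]
is estimated by \eqref{odd} and \eqref{rho}, and so is $\Div\dot\beta$.
\end{proof}

\subsection{Terms which gain a derivative}
We call a cubic form $T(V)=\cT(V,V,V)$ \emph{regular} if $\cT$ is trilinear and
\begin{equation}\label{reg}
|\cT(V_1,V_2,V_3)|\lesssim\|V_1\|_{-3}\min\big\{\|V_2\|_{-1}\|V_3\|_0,\ \|V_2\|_0\|V_3\|_{-1}\big\}.
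\end{equation}
Let $\Pi_a$ be the orthogonal projection onto $\varphi_a$, acting on each component, and let $\Pi=\sum_{a\le K}\Pi_a$. The resonant part of $T$ is
\[
\overline T(V)=\lim_{\tau_0\to\infty}\frac1{\tau_0}\int_0^{\tau_0}T(e^{\tau\bL}\Pi V)\,d\tau .
\]

\begin{proposition}\label{prop:nf}
Let $T$ be regular with $\overline T=0$. There is a cubic form $N$ with $|N(V)|\lesssim\|V\|_0^3$ such that for every $V\in C(I;\cV^0)\cap C^1(I;\cV^{-1})$,
\[
\Big|\frac d{dt}N(V)-T(V)\Big|\lesssim\|V\|_0^2\,\|V_t-\bL V\|_{-1}.
\]
\end{proposition}
\begin{proof}
We divide by the frequency using an integral formula of the kind employed in \cite{BDM}. Let $\chi\in C_c^\infty(-1,1)$ be real, even, and equal to $1$ near $0$. The function $(1-\chi(\lambda))/(i\lambda)$ belongs to $H^1(\R)$, so it equals $\int\kappa(\tau)e^{i\lambda\tau}d\tau$ for a real $\kappa\in L^1(\R)$. Put $\kappa_a(\tau)=\kappa(\delta\tau/\omega_a)$. Then $\|\kappa_a\|_{L^1}\lesssim\omega_a$, and $\int\kappa_ae^{i\lambda\tau}d\tau=1/(i\lambda)$ for $|\lambda|\ge\delta/\omega_a$. Define
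\[
\cC(V_1,V_2,V_3)=\sum_a\int_\R\kappa_a(\tau)\,\cT\big(e^{\tau\bL}\Pi_aV_1,e^{\tau\bL}V_2,e^{\tau\bL}V_3\big)\,d\tau,\qquad N(V)=\cC(V,V,V).
\]
Since $\sum\omega_a^{-2}<\infty$, we have $\sum_a\omega_a\|\Pi_aV_1\|_{-3}\lesssim\|V_1\|_{-1}$. So $\cC$ satisfies \eqref{reg} with $\|V_1\|_{-1}$ in place of $\|V_1\|_{-3}$. In particular, any one argument of $\cC$ may be in $\cV^{-1}$ if the other two are in $\cV^0$.

We claim that
\begin{equation}\label{homC}
\cC(\bL V,V,V)+\cC(V,\bL V,V)+\cC(V,V,\bL V)=T(V)-\overline T(V).
\end{equation}
Both sides are continuous on $\cV^0$, so we may suppose that $V$ is a finite sum of complex eigenvectors of $\bL$. Consider three of these, whose eigenvalues add up to $i\Lambda$. If $\Lambda\ne0$, then $\cC=\cT/(i\Lambda)$ on this triple by Lemma \ref{lem:div}, so its contribution to the left side is $\cT$. If $\Lambda=0$, it contributes nothing. By Lemma \ref{lem:div} again, the triples with $\Lambda=0$ make up exactly $\overline T(V)$. This proves \eqref{homC}. To conclude, differentiate $N(V)$ and write $V_t=\bL V+(V_t-\bL V)$.
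\end{proof}

\section{Relations between the nonlinear and the linear quantities}\label{sec:rel}

We show that the two highest time derivatives determine all the others, and that the functions $z_j$ give the others up to a quadratic error. This lets us replace a lower derivative of $y$, whose regularity in the scale $\cH^s$ is limited by that of $w$, by a function that lies high in this scale.

\begin{lemma}\label{lem:Y}
Let $\iota\in\{0,1\}$. For $V=(y_k,y_{k+1})$ small in $\cV^{-\iota}$, the system \eqref{comp} has a unique small solution $y_j=Y_j(V)\in X_{j+\iota}$. The maps $Y_j$ are analytic, and
\[
\|Y_j(V)-z_j(V)\|_{X_{j+\iota}}\lesssim\|V\|_{-\iota}^2 .
\]
For $V$ small in $\cV^0$ the two solutions agree. For such $V$ put $y_{k+2}=-\cN_k(y_0,\dots,y_k)$. Then the derivative of $Y_j$, taken in the case $\iota=1$, satisfies
\begin{equation}\label{cons}
dY_j(V)(y_{k+1},y_{k+2})=y_{j+1},\qquad j\le k+1 .
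\end{equation}
\end{lemma}
\begin{proof}
By \eqref{Nj}, the map
\[
(y_j)_{j\le k+1}\longmapsto\big((y_{j+2}+\cN_j)_{j\le k-1},\ y_k,\ y_{k+1}\big)
\]
is analytic from a neighborhood of $0$ in $\prod X_{j+\iota}$ to $\prod Z_{j+\iota}\times\cV^{-\iota}$. Its derivative at $0$ is triangular, with the isomorphisms $\cL:X_{j+\iota}\to Z_{j+\iota}$ and the identity on the diagonal. The inverse function theorem gives $Y_j$, and its linear part is $z_j$ by \eqref{z}. The two solutions agree by uniqueness for $\iota=1$.

By the definition of $\cN_j$ we have $\sum_{l\le j}(\partial_{y_l}\cN_j)\,y_{l+1}=\cN_{j+1}$. So $(y_{j+1})_{j\le k+1}\in\prod X_{j+1}$ solves the linearization of \eqref{comp}, and its last two components are $(y_{k+1},y_{k+2})$. That linear system has a unique solution, which gives \eqref{cons}.
\end{proof}

In particular, small admissible data correspond exactly to small $V\in\cV^0$, and their size is comparable to $\|V\|_0$. For such $V$ we write
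\[
\cN_k(Y_0(V),\dots,Y_k(V))=\cA(Y_0(V))v+F(V).
\]
Let $c_j=\binom kj$ for $j<k/2$, and $c_j=\frac12\binom kj$ for $j=k/2$.

\begin{lemma}\label{lem:F}
The map $F$ is analytic from a neighborhood of $0$ in $\cV^0$ to $L^2$, and
\[
F(V)=\sum_{1\le j\le k/2}c_j\,\cB[z_j]z_{k-j}+O_{L^2}(\|V\|_0^3).
\]
\end{lemma}
\begin{proof}
The map $F$ is the sum of the terms \eqref{faa} of $\cN_k$ with $i\ge2$. In each of them the last argument lies in $X_{k-1}=\cH^2$ and the others lie in $\cY$. So each term is in $L^2$, and the terms with $i\ge3$ are cubic. In the terms $c_j\,d^2\cN(y_0)[y_j,y_{k-j}]$ we replace $y_0$ by $0$, and $y_j,y_{k-j}$ by $z_j,z_{k-j}$, using Lemma \ref{lem:Y}.
\end{proof}

Now let $y$ be a small solution as in Theorem \ref{thm:lwp}. Put $v=\partial_t^ky$, $V=(v,v_t)$ and $e=\|V\|_0$, and abbreviate $m=m(y)$ and $b=b(y)$. Then $\partial_t^jy=Y_j(V)$, and
\begin{equation}\label{veq}
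v_{tt}+\cA(y)v=-F(V).
\end{equation}
Lemmas \ref{lem:N}, \ref{lem:Y} and \ref{lem:F} give
\begin{gather}
\|(m,b)\|_\cX\lesssim e,\qquad \|m_t-m_1[z_1]\|_\cX+\|b_t-b_1[z_1]\|_\cX\lesssim e^2,\label{mb}\\
v_{tt}+\cL v=-\cQ(V)+O_{\cH^{-1}}(e^3),\qquad \cQ(V):=\sum_{0\le j\le k/2}c_j\,\cB[z_j]z_{k-j}.\label{Q}
\end{gather}
In particular
\begin{equation}\label{weak}
\|V_t-\bL V\|_{-1}\lesssim e^2 .
\end{equation}

\begin{remark}\label{rem:moll}
In the computations below we may proceed as if $v$ were smooth in $t$ with values in $\cH^2$. Indeed, $v=\partial_ty_{k-1}$, where $y_{k-1}$ is bounded in $\cH^2$, and $\cA(y)$ is $C^1$ in $t$ as an operator from $\cH^2$ to $L^2$. So the mollifications $v^\eta$ of $v$ in time are smooth with values in $\cH^2$. By Friedrichs' commutator lemma, $v^\eta_{tt}+\cA(y)v^\eta\to-F$ in $L^2_{\rm loc}(dt;L^2)$. The identities below, in integrated form, involve only this quantity and $V\in\cV^0$, so they pass to the limit.
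\end{remark}

\section{Energy Estimates}\label{sec:energy}

Let $A=1+m$ and $\Gamma=(\cL^{-k}-I)\Pi$. We use three functionals:
\begin{align*}
E_0&=\tfrac12\|v_t\|_{L^2}^2+\tfrac12\ip{\cA(y)v}v,\\
E_1&=\int_0^\pi\Big(\frac\alpha2\big(v_t^2+Av_\theta^2\big)+\beta v_tv_\theta+\mu\,vv_t\Big)\varrho\,d\theta,\\
E_2&=\tfrac12\ip{\Gamma v_t}{v_t}+\tfrac12\ip{\Gamma\cL v}v .
\end{align*}
The first is the natural energy of \eqref{veq}. The second, in which $\alpha,\beta,\mu$ are evaluated at $V(t)$, accounts for the change of coordinates. The third gives the first $K+1$ modes the weights that they have in the conserved energy of $y$.

\begin{lemma}\label{lem:cubic}
There is a regular cubic form $T$ with $\overline T=0$ such that, for $e$ small,
\[
\frac d{dt}(E_0+E_1+E_2)=T(V)+O(e^4).
\]
\end{lemma}
\begin{proof}
In cubic forms we write $V=(v,v')$. Integrals are taken with respect to $\varrho\,d\theta$.

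\emph{Step 1: the natural energy.} By \eqref{veq}, \eqref{mb} and Lemma \ref{lem:F}, $\frac d{dt}E_0=T_0(V)+O(e^4)$, where
\begin{equation}\label{T0}
T_0=\tfrac12\ip{\cB[z_1]v}v-\sum_{1\le j\le k/2}c_j\ip{\cB[z_j]z_{k-j}}{v'} .
\end{equation}
Since $c_1=k$ and $\cL z_{k-1}=-v'$, we have
\[
T_0=\int m_1[z_1]\big(\tfrac12v_\theta^2+k\,v'^2\big)+R_0,
\]
where
\[
R_0=\tfrac12\ip{b_1[z_1]v}v-k\ip{(\cB[z_1]-m_1[z_1]\cL)z_{k-1}}{v'}-\sum_{2\le j\le k/2}c_j\ip{\cB[z_j]z_{k-j}}{v'} .
\]
The form $R_0$ is regular. To see this, let the factor $z_j$ in brackets depend on $V_1$, and estimate it by \eqref{low}. The first term is then clearly regular. In the other terms let $z_{k-j}$ depend on $V_2$ and $v'$ on $V_3$. There are two cases.
\begin{itemize}
\item If $(V_2,V_3)\in\cV^{-1}\times\cV^0$, then $z_{k-j}\in\cH^j$ and $v'\in L^2$.
\item If $(V_2,V_3)\in\cV^0\times\cV^{-1}$, then $z_{k-j}\in\cH^{j+1}$ and $v'\in\cH^{-1}$.
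\end{itemize}
In both cases Lemma \ref{lem:K} gives the required bound.

\emph{Step 2: the change of coordinates.} Put $G=v_{tt}-\Div(Av_\theta)$. Integration by parts gives
\begin{align*}
\frac d{dt}\int\frac\alpha2(v_t^2+Av_\theta^2)&=\int\tfrac12\alpha_tv_t^2+\tfrac12(\alpha A)_tv_\theta^2-A\alpha_\theta v_tv_\theta+\alpha v_tG,\\
\frac d{dt}\int\beta v_tv_\theta&=\int\beta_tv_tv_\theta-\tfrac12(\Div\beta)v_t^2+\big(\tfrac12\Div(A\beta)-A\beta_\theta\big)v_\theta^2+\beta v_\theta G,\\
\frac d{dt}\int\mu vv_t&=\int\mu_tvv_t+\mu v_t^2-\mu Av_\theta^2-A\mu_\theta vv_\theta+\mu vG .
\end{align*}
The boundary terms $\varrho\beta v_t^2$ and $\varrho\beta Av_\theta^2$ in the second line vanish. Indeed, they have limits at the endpoints, $|\beta|\lesssim\sin\theta$, and $\varrho v_t^2$ and $\varrho v_\theta^2$ are integrable.

By \eqref{veq} and \eqref{mb}, $G=-qv+O_{L^2}(e^2)$. By \eqref{abm} and \eqref{weak}, $(\alpha_t,\beta_t,\mu_t)=(\dot\alpha,\dot\beta,\dot\mu)+O_{L^\infty}(e^2)$. Hence $\frac d{dt}E_1=T_1(V)+O(e^4)$, where
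\begin{align*}
T_1={}&\int\big(\tfrac12\dot\alpha-\tfrac12\Div\beta+\mu\big)v'^2+\big(\tfrac12\dot\alpha-\beta_\theta+\tfrac12\Div\beta-\mu\big)v_\theta^2+(\dot\beta-\alpha_\theta)v'v_\theta\ +R_1,\\
R_1={}&\int(\dot\mu-q\alpha)vv'+\big(\tfrac12\Div(\mu_\theta+q\beta)-q\mu\big)v^2 .
\end{align*}
By \eqref{hom}, the coefficients of $v'^2$, $v_\theta^2$ and $v'v_\theta$ in $T_1$ are $-k\,m_1[z_1]$, $-\frac12m_1[z_1]$ and $0$. Therefore
\[
T_0+T_1=R_0+R_1 .
\]
By \eqref{abm}, the coefficient of $vv'$ in $R_1$ is bounded in $\cX$ by $C\|V\|_{-3}$, and that of $v^2$ is bounded in $L^\infty$ by $C\|V\|_{-3}$. So $R_1$ is regular.

\emph{Step 3: the low modes.} The operator $\Gamma$ has finite rank and commutes with $\cL$. By \eqref{Q}, $\frac d{dt}E_2=T_2(V)+O(e^4)$, where
\[
T_2=-\ip{\cQ(V)}{\Gamma v'}=-\sum_{0\le j\le k/2}c_j\ip{z_{k-j}}{\cB[z_j]\Gamma v'} .
\]
This form is regular, since $\|z_{k-j}\|_{L^2}+\|\Gamma v'\|_{\cH^2}\lesssim\|V\|_{-1}$. Thus $T=T_0+T_1+T_2$ is regular.

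\emph{Step 4: the resonant part.} Let $V=\Pi V$, and evaluate all forms along $e^{\tau\bL}V=(\by^{(k)},\by^{(k+1)})$. Here $\by$ is a trigonometric polynomial in $\tau$ with values in $\cY$. We write $\simeq$ for equality up to the $\tau$-derivative of a bounded function.

The identities of Step 2 with $A=1$ and $G=-qv$ show that $T_1\simeq0$. By Leibniz' rule $\cQ=\frac12\partial_\tau^k(\cB[\by]\by)$, and \eqref{T0} gives
\[
T_0=\tfrac12\partial_\tau\ip{\cB[\by]\by^{(k)}}{\by^{(k)}}-\ip\cQ{\by^{(k+1)}} .
\]
On the range of $\Pi$ we have $I+\Gamma=\cL^{-k}$. We integrate by parts $k$ times in $\tau$ and use $-\by''=\cL\by$. This gives
\[
T\simeq-\tfrac12\ip{\partial_\tau^k(\cB[\by]\by)}{\cL^{-k}\by^{(k+1)}}\simeq-\tfrac12\ip{\cB[\by]\by}{\by'}=-\tfrac16\,\partial_\tau\ip{\cB[\by]\by}{\by}\simeq0 .
\]
The equality uses the full symmetry of $\ip{\cB[\cdot]\,\cdot}{\cdot}$. Hence $\overline T=0$.
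\end{proof}

\begin{proposition}\label{prop:energy}
There are $\epsilon_2,C_1,C_2>0$ and a functional $E$ of $V$ such that, along any solution with $e\le\epsilon_2$,
\[
C_1^{-1}e^2\le E\le C_1e^2,\qquad \Big|\frac{dE}{dt}\Big|\le C_2e^4 .
\]
\end{proposition}
\begin{proof}
Apply Proposition \ref{prop:nf} to the form $T$ of Lemma \ref{lem:cubic}, and put $E=E_0+E_1+E_2-N(V)$. The bound on $dE/dt$ follows from \eqref{weak}. Moreover
\[
E=\tfrac12\sum_{a\le K}\omega_a^{-2k}\|\Pi_aV\|_0^2+\tfrac12\sum_{a>K}\|\Pi_aV\|_0^2+O(e^3),
\]
which is comparable to $e^2$ when $e$ is small.
\end{proof}

\section{Long Time Well-posedness}\label{sec:long}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to consider $t\ge0$. Initially $e(0)\le\epsilon$. Let $M=2C_1$ and $c=C_1/(C_2M^4)$. Choose $\epsilon_0$ so small that $M\epsilon_0\le\epsilon_2$, and so that Theorem \ref{thm:lwp} applies whenever $e\le M\epsilon_0$. This is possible by Lemma \ref{lem:Y}.

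Suppose that the solution exists and satisfies $e\le M\epsilon$ on $[0,t_0]$, where $t_0\le c\epsilon^{-2}$. Proposition \ref{prop:energy} then gives, on this interval,
\[
e^2\le C_1\big(C_1\epsilon^2+C_2M^4\epsilon^4t_0\big)\le2C_1^2\epsilon^2=\tfrac12M^2\epsilon^2 .
\]
By Theorem \ref{thm:lwp} the solution extends to $[0,t_0+1]$, and $e$ is continuous there. A continuity argument shows that the solution exists, with $e\le M\epsilon$, on all of $[0,c\epsilon^{-2}]$. Lemma \ref{lem:Y} converts this into the bound on the size. The pointwise bounds follow from Lemma \ref{lem:ell}, since $X_0=X_1=\cY$.
\end{proof}

\section{Local Well-Posedness}\label{sec:lwp}

\begin{proof}[Proof of Theorem \ref{thm:lwp}]
Lemmas \ref{lem:Y} and \ref{lem:F} use neither \eqref{H} nor the existence of a solution. They allow us to regard
\begin{equation}\label{closed}
v_{tt}+\cA(Y_0(V))v+F(V)=0,\qquad V=(v,v_t),
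\end{equation}
as a closed equation for $v$. We solve it with $V(0)=(y_k,y_{k+1})$.

Apply the projection $\sum_{a\le\nu}\Pi_a$ to \eqref{closed} and to the data, and let $V^\nu$ solve the resulting system of ordinary differential equations. While $e=\|V^\nu\|_0$ is small we have $\|V^\nu_t\|_{-1}\lesssim e$. Lemma \ref{lem:Y} with $\iota=1$ then gives $\|\partial_tY_0(V^\nu)\|_\cY\lesssim e$. Hence the energy $E_0$, formed with $y=Y_0(V^\nu)$, is comparable to $e^2$ and satisfies $|dE_0/dt|\lesssim e^3$. For $\epsilon$ small it follows that $V^\nu$ exists on $[-2,2]$, that $e\lesssim\epsilon$ there, and that $V^\nu$ is Lipschitz with values in $\cV^{-1}$, uniformly in $\nu$.

The embedding $\cV^0\subset\cV^{-1}$ is compact. So a subsequence converges in $C([-2,2];\cV^{-1})$, and weakly in $\cV^0$ at each time, to a limit $V$ with the same bounds. Put $y_j=Y_j(V)$. By Lemma \ref{lem:Y}, $Y_j(V^\nu)\to y_j$ in $\cY$ for $j\le k/2$, and weakly in $\cH^1$ for all $j\le k$. Each term \eqref{faa} of $\cN_k$ is therefore an operator from $\cH^1$ to $\cH^{-1}$ which converges in norm, applied to a weakly convergent sequence. Thus $V$ solves \eqref{closed}, that is, $V_t=(y_{k+1},y_{k+2})$ almost everywhere.

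By the chain rule and \eqref{cons}, $\partial_ty_j=y_{j+1}$ in $X_{j+1}$ for $j\le k+1$. In particular $y=y_0$ belongs to $C^2([-2,2];\cY)$. It solves \eqref{eq} by the case $j=0$ of \eqref{comp}, and it has the given data by the uniqueness in Lemma \ref{lem:Y}.

The argument of Remark \ref{rem:moll} now applies to $v$. We use the energy inequality for differences of the mollifications $v^\eta$, starting from a Lebesgue point of $V$. It shows that $(v^\eta,v^\eta_t)$ is a Cauchy family in $C([-1,1];\cV^0)$. Hence $V$ is continuous with values in $\cV^0$, and each $y_j$ is continuous with values in $X_j$.

Finally, let $\tilde y\in C^2([-1,1];\cY)$ be another solution with the same data. As long as $\tilde y$ is small in $\cY$, the difference $u=y-\tilde y$ solves
\[
u_{tt}+\Big(\int_0^1\cA(\tilde y+\vartheta u)\,d\vartheta\Big)u=0
\]
with zero data. The energy estimate gives $u=0$, and by continuity $\tilde y=y$ on $[-1,1]$.
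\end{proof}

\appendix
\section{The Pulsation Spectrum}\label{app}

Here we allow $0\le n<5$. We write $\lambda_a(n)$ for the eigenvalues of $\cL$, so that $\lambda_a=\omega_a^2$ when $n<3$, and we put $\sigma=\frac54+\frac n2$.

\begin{lemma}\label{lem:asym}
We have $\lambda_a=(a+\sigma)^2+O(1)$, uniformly for $a\ge0$ and $0\le n\le3$. For $n=0$, $\lambda_a=(a+1)(a+\frac32)$. For $n=\frac32$ there is $W>0$ such that $\lambda_a=(a+2)^2-W+o(1)$ as $a\to\infty$.
\end{lemma}
\begin{proof}
Let $\varrho_J=\sin^4\frac\theta2\cos^{2n+1}\frac\theta2$ and $\cL_Jf=-\varrho_J^{-1}(\varrho_Jf_\theta)_\theta$. The Jacobi polynomials in $\cos\theta$ form a complete system of eigenfunctions of $\cL_J$, with eigenvalues $a(a+2\sigma)$ \cite{Sz}. By \eqref{rho}, multiplication by $h$ transforms $\cL$ unitarily into $\cL_J+q-(\cL_Jh)/h$. The added potential is bounded because $h^{\pm1}\in\cX$. So the spectrum is discrete, and the min-max principle gives the first claim. For $n=0$ we have $w=1-x^2/6$ and $\ell^2=q=\frac32$, and $h$ is constant. This gives the second claim.

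For $n=\frac32$ put $\zeta=x\sqrt w$, so that $\varrho=\zeta^4$. From \eqref{ode} we find $\zeta_{\theta\theta}=-\frac12\ell^2(g+w^{3/2})\zeta$. Hence
\[
\zeta^2\cL\zeta^{-2}=-\partial_\theta^2+\frac2{\sin^2\theta}+\tilde q,\qquad \tilde q=-2\Big(\log\frac\zeta{\sin\theta}\Big)_{\theta\theta}-\ell^2\Big(2w^{3/2}+\frac g2\Big).
\]
By Lemma \ref{lem:coef}, $\log(\zeta/\sin\theta)\in\cX$. So $\tilde q$ is bounded, and its first term has integral zero.

Without $\tilde q$ the eigenvalues are $j^2$, where $j=a+2$, and the eigenfunctions are $u_j=j\cos j\theta-\cot\theta\sin j\theta$. They satisfy $|u_j|\le2j$ and $\int u_j^2\,d\theta=\frac\pi2(j^2-1)$. The gaps between eigenvalues are of order $j$, so first order perturbation theory gives
\[
\lambda_a=j^2+\frac{\int\tilde q\,u_j^2\,d\theta}{\int u_j^2\,d\theta}+O(1/j).
\]
By dominated convergence and the Riemann--Lebesgue lemma, the quotient tends to $\frac1\pi\int\tilde q\,d\theta$. This proves the last claim, with $W=\frac{\ell^2}\pi\int_0^\pi(2w^{3/2}+g/2)\,d\theta$.
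\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:div}]
Write $\omega_a=a+\sigma+r_a$, so that $r_a\to0$. For $0<n<3$, the number $\sigma$ is an integer only if $n=\frac32$. In that case $r_a=-(W+o(1))/(2(a+2))$. In both cases $\dist(\omega_a,\Z)\gtrsim1/\omega_a$ for large $a$, and \eqref{H} extends this bound to all $a$.

For the second assertion we may assume that $a_1\le a_2\le a_3$, since the bound is strongest when $a_1$ is the smallest index. Up to sign, the only sum that can be smaller than $\omega_0$ is
\[
\Lambda=\omega_{a_1}+\omega_{a_2}-\omega_{a_3}\in\Z+\sigma+r_{a_1}+r_{a_2}-r_{a_3}.
\]
Suppose first that $a_1\ge a_*$, with $a_*$ large. If $\sigma\notin\Z$, then $|\Lambda|\ge\frac12\dist(\sigma,\Z)$. If $\sigma=2$, then
\[
r_{a_1}+r_{a_2}-r_{a_3}=-\frac W2\Big(\frac1{a_1+2}+\frac1{a_2+2}-\frac1{a_3+2}\Big)+o\Big(\frac1{a_1}\Big).
\]
This is small, and its modulus is at least $W/(4(a_1+2))$ because $a_2\le a_3$. So $|\Lambda|\gtrsim1/\omega_{a_1}$.

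Suppose next that $a_1<a_*$. Since $\Lambda\in\Z+\omega_{a_1}+r_{a_2}-r_{a_3}$, we have $|\Lambda|\ge\frac12\dist(\omega_{a_1},\Z)$ for large $a_2$. If $a_2$ is also bounded, then $|\Lambda|\ge1$ for large $a_3$. Finitely many triples remain. We choose $K$ to bound their indices, and we decrease $\delta$ to accommodate those with $\Lambda\ne0$.
\end{proof}

\begin{lemma}\label{lem:an}
Each $\lambda_a(n)$ is real analytic on $(0,5)$ and continuous on $[0,5)$.
\end{lemma}
\begin{proof}
Call a quantity \emph{good} if it is analytic for $0<n<5$ and continuous for $0\le n<5$. We split the star at the point $x_1(n)$ where $w=\frac12$. On $[0,x_1]$, equation \eqref{LE} is a Volterra equation in which $w$ stays away from $0$. So $w$ and $x_1$ are good.

On $[x_1,R]$ we use $s=w\in[0,\frac12]$ as the variable. With $\mathcal M=x^3g>0$ we have
\[
x_s=-x^2/\mathcal M,\qquad \mathcal M_s=-x^4s^n/\mathcal M .
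\]
The map $n\mapsto s^n\in L^1(0,\frac12)$ is good. Hence $x$ and $\mathcal M$ are good as elements of $C[0,\frac12]$, and so is
\[
\pi\ell=\int_0^{x_1}w^{-1/2}dx+\int_0^{1/2}s^{-1/2}\,\frac{x^2}{\mathcal M}\,ds .
\]

As in the proof of Lemma \ref{lem:ell}, a solution of $\cL f=\lambda f$ lies in $\cH^1$ near an endpoint only if $\varrho f_\theta$ vanishes there, and such solutions form a line. At the surface this line is spanned by the solution $f_+$ of the Volterra equation
\[
f(0)=1,\qquad f_s(s)=\frac1{\ell^2x^2\mathcal M}\int_0^1\vartheta^n\Big[\frac{x^6}{\mathcal M}(q-\lambda)f\Big](\vartheta s)\,d\vartheta .
\]
At the center it is spanned by the solution $f_-$ of
\[
f(0)=1,\qquad f_x(x)=\frac x{\ell^2w^{n+1}}\int_0^1\vartheta^4\big[w^n(q-\lambda)f\big](\vartheta x)\,d\vartheta .
\]
Picard iteration shows that the Wronskian $\mathcal W=\varrho(f_-\partial_\theta f_+-f_+\partial_\theta f_-)$, evaluated at $x_1$, is entire in $\lambda$ and good in $n$, locally uniformly in $\lambda$.

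The zeros of $\mathcal W$ are the eigenvalues. They are simple zeros, because $\partial_\lambda\mathcal W=\pm\ip{f_-}{f_+}\ne0$ at each of them. They are also real and bounded below by $\min q$. The lemma follows from the implicit function theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
The second assertion was shown at the start of the proof of Lemma \ref{lem:div}, without the use of \eqref{H}.

For the first, restrict $n\in(0,3)$ to the complement of a neighborhood of $\frac32$. Then $\dist(\sigma,\Z)$ is bounded below. By Lemma \ref{lem:asym}, only finitely many pairs of integers $a\ge0$, $j\ge1$ can satisfy $\lambda_a(n)=j^2$ for some such $n$. For each pair, $\lambda_a(n)-j^2$ is analytic on $(0,5)$ and continuous at $n=0$. It does not vanish at $n=0$, because $(a+1)(a+\frac32)$ lies strictly between $(a+1)^2$ and $(a+2)^2$. Hence it has finitely many zeros in $(0,3]$.
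\end{proof}

The exceptional set is not empty. Indeed $\lambda_0(0)=\frac32$, while $\lambda_0(3)=0$ because $q=0$ for $n=3$. So $\omega_0=1$ for some $n\in(0,3)$.

\section*{Notations}
\begin{center}
\begin{tabular}{ll}
$w,\ g,\ R,\ \ell$ & Lane--Emden profile, $-w'/x$, radius, acoustic radius divided by $\pi$\\
$\theta,\ \varrho,\ \Div$ & acoustic coordinate, weight, weighted divergence; see \eqref{L}\\
$\cL,\ \omega_a,\ \varphi_a$ & linearized operator, its frequencies and its eigenfunctions\\
$\cA,\ m,\ b,\ \cB$ & $d\cN(y)$, its variable coefficients, and $d^2\cN(0)$; see \eqref{A}\\
$\cX,\ \cY,\ \cH^s,\ X_j,\ Z_j$ & function spaces of Section \ref{sec:tools}\\
$V,\ \cV^s,\ e$ & $(\partial_t^ky,\partial_t^{k+1}y)$, the space $\cH^{s+1}\times\cH^s$, and $\|V\|_0$\\
$Y_j,\ z_j$ & $\partial_t^jy$ as a function of $V$, and its linear part\\
$\alpha,\ \beta,\ \mu$ & multipliers of Proposition \ref{prop:coord}
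\end{tabular}
\end{center}

\end{document}
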